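\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\Id}{\operatorname{Id}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{Nonnegative Ricci curvature with flat ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In each dimension greater than three, we construct a complete manifold of nonnegative Ricci curvature that is flat outside of a compact set and has positive Ricci curvature somewhere. The four dimensional examples coincide at infinity with flat cones $\R^4/\Gamma$. As a consequence, the corresponding orbifold singularities can be resolved, for any metric, within an arbitrarily small ball and with no loss in the lower Ricci bound. The examples also show that rigidity theorems of Schroeder-Strake and Hang-Wang fail for quotients of the three-sphere.
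\end{abstract}

\maketitle

\section{Introduction} \label{sect1}

Lott defined the Ricci curvature of certain singular Riemannian metrics as a measure, and computed it for gluings and for cones \cite{Lott16}. He raised the problem of smoothing a metric with nonnegative Ricci measure, allowing a small loss in the lower bound \cite[Section 4.6]{Lott16}. We consider here the sharpest local form of this problem. Can a singularity be removed with no loss in the lower bound, and with no change to the metric away from the singularity?

For a two dimensional cone of angle less than $2\pi$ the answer is yes, since the curvature at the vertex can be spread over a small disk. In higher dimension the vertex of a cone carries no Ricci measure; see \cite[Sections 4.3 and 5.3]{Lott16}. A flat cone $\R^n/\Gamma$ thus has no curvature to spend. A local smoothing of it would be a complete manifold with $\Ric \ge 0$ that is flat outside of a compact set.

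One example of such a manifold is the product of a smoothed two dimensional cone with a flat torus. Beyond this, the classical results are rigidity theorems. Greene and Wu showed that if the sectional curvature is nonnegative then the manifold is flat unless it has a flat soul of codimension two \cite{GW}. Schroeder and Strake showed that a compact manifold with $\Ric \ge 0$, which is flat near its convex boundary, is flat if the boundary is simply connected, or if it is even dimensional and somewhere strictly convex \cite{SS}. Hang and Wang strengthened the first of these statements \cite{HW07}. In particular, the vertex of $\R^n/\Gamma$ cannot be smoothed locally when $n$ is odd.

We show that in general there is no rigidity.

\begin{theorem} \label{main}
For each $n \ge 4$ there is a complete connected noncompact $n$-dimensional Riemannian manifold with $\Ric \ge 0$, which is flat outside of a compact set and has $\Ric > 0$ at some point.
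\end{theorem}

There is no such manifold of dimension three; see Remark \ref{dim3}. In dimension four we can take the end to be a flat cone.

\begin{theorem} \label{four}
For each $j \ge 1$ there is a group $\Gamma_j \subset \SO(4)$ of order $120(31+60j)$, acting freely on $S^3$, and a complete connected Riemannian four-manifold $M$ with a compact domain $M_0$, such that
\begin{enumerate}
\item $\Ric > 0$ on the interior of $M_0$, and
\item $M - M_0$ is isometric to the complement of a closed ball around the vertex of $\R^4/\Gamma_j$.
\end{enumerate}
\end{theorem}

This gives a local resolution for an arbitrary metric.

\begin{theorem} \label{surgery}
Let $(X,g)$ be a four dimensional Riemannian orbifold with $\Ric \ge \kappa g$, where $\kappa \in \R$. Let $x \in X$ have local group $\Gamma_j$. For any $\epsilon > 0$, one can replace a neighborhood of $x$ in $B(x,\epsilon)$ by a smooth manifold, leaving the metric unchanged outside of $B(x,\epsilon)$, so that the new metric $\widetilde{g}$ satisfies $\Ric \ge \kappa \widetilde{g}$. The inequality is strict somewhere.
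\end{theorem}

The orbifold is allowed to be Einstein, or even flat. Truncating the manifold of Theorem \ref{four}, and applying Theorem \ref{surgery} to the quotient of a hemisphere, gives the following.

\begin{corollary} \label{cor}
There are compact connected four-manifolds, with boundary isometric to the round $S^3/\Gamma_j$, of each of the following two kinds.
\begin{enumerate}
\item $\Ric \ge 0$, the boundary is strictly convex, and the metric is flat near the boundary but is not flat.
\item $\Ric \ge 3g$, the boundary is totally geodesic, and the metric has constant curvature one near the boundary but is not Einstein.
\end{enumerate}
\end{corollary}

Part (1) shows that the topological hypotheses in \cite{SS,HW07} cannot be dropped. Part (2) should be compared with the theorem of Hang and Wang that a compact $n$-manifold with $\Ric \ge (n-1)g$, whose boundary is convex and isometric to the unit sphere, is a hemisphere \cite{HW09}.

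A first attempt at Theorem \ref{four} would be to cut off a Ricci-flat ALE metric, and to pay for the error with a conformal factor. There are two difficulties. The conformal factor has to be fed by positive Ricci curvature in the interior, and there is none. Also, a conformal factor that decays like $r^{-a}$ increases the Ricci tensor only when $a > 4$, while the error is typically of order $r^{-4}$.

We deal with both by using the Gibbons-Hawking ansatz over a curved base. The quotient of $\R^3$ by the icosahedral group is the double of a convex cone. Rounding off the tip of this convex cone creates a nonnegative Ricci measure \cite[Section 4.2]{Lott16}, and changes nothing outside of a compact set. The price is that the base has three singular rays. They disappear in the total space, where they become exceptional fibers of a Seifert fibration. The icosahedral symmetry at infinity then makes the total space flat to order $r^{-6}$.

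Here is how the construction relates to earlier work. For scalar curvature, flat ends can be obtained by applying an argument of Lohkamp \cite{Lohkamp} to LeBrun's metrics of negative mass \cite{LeBrun}. Anderson glued Ricci-flat ALE spaces into orbifolds of positive Ricci curvature \cite{Anderson}. Zhou showed that each $S^3/\Gamma$, after being shrunk, is the link of the asymptotic cone of a four-manifold with $\Ric \ge 0$ \cite{Zhou}. Those cones are not flat, and have positive curvature available for gluing. We use the ansatzes of Gibbons-Hawking \cite{GH} and Calabi \cite{Calabi}, the method of Aubin and Ehrlich for spreading positive Ricci curvature \cite{Aubin,Ehrlich}, a smoothing of doubles in the spirit of Perelman \cite{Perelman}, and Deruelle's expanding solitons \cite{Deruelle}. The passage to higher dimension is a variant of known constructions on principal bundles \cite{BB,GPT}.

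Section \ref{sect2} collects the formulas that we need. Section \ref{sect3} is about spreading positive Ricci curvature. In Section \ref{sect4} we build the three dimensional base. Theorems \ref{four} and \ref{surgery} are proved in Section \ref{sect5}, and Theorem \ref{main} in Section \ref{sect6}.

\section{Background} \label{sect2}

We write $\Delta$ for the trace of the Hessian. On a cone with radial coordinate $r$, the notation $T = O(r^a)$ means that $|\nabla^m T| \le C_m r^{a-m}$ for all $m \ge 0$, either near the vertex or near infinity. We fix a smooth nonincreasing function $\zeta$ that is one on $(-\infty,1]$, positive on $(-\infty,2)$ and zero on $[2,\infty)$.

For a function $\psi$ on a Riemannian manifold of dimension $n \ge 3$, put
\[
\A\psi = (n-2) \nabla^2 \psi + (\Delta \psi) g.
\]
Then
\begin{equation} \label{conf}
\Ric(e^{-2\psi} g) = \Ric(g) + \A\psi + (n-2)\left( d\psi^2 - |d\psi|^2 g \right).
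\end{equation}
For a radial function on a four dimensional cone, the radial and tangential eigenvalues of $\A\psi$ are
\begin{equation} \label{radial}
3\left( \psi'' + \psi'/r \right) \quad \text{and} \quad \psi'' + 5\psi'/r.
\end{equation}
In particular, $\A r \ge 3r^{-1} g$ and $\A r^{-5} \ge 5 r^{-7} g$.

Let $(Y,\gamma)$ be an oriented Riemannian three-orbifold. Let $\pi : P \to Y$ be a circle orbibundle, with fibers of period $2\pi$. Let $\theta$ be a connection, and write its curvature as $d\theta = *\omega$. We omit pullbacks from the notation. Consider the metric $g = e^{\phi} \gamma + e^{-\phi} \theta^2$, and put $\sigma = \Delta\phi + e^{-2\phi} |\omega|^2$. By the Kaluza-Klein formulas, its Ricci curvature is $\frac12 e^{-\phi} \sigma$ on a unit vertical vector, and is
\[
\Ric(\gamma) - \tfrac12 \left( d\phi^2 - e^{-2\phi} \omega^2 \right) - \tfrac12 \sigma \gamma
\]
on horizontal vectors. The mixed component is proportional to $*d(e^{-2\phi} \omega)$. Hence if $U$ is a positive harmonic function and $d\theta = *dU$, then
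\begin{equation} \label{GH}
g = U\gamma + U^{-1} \theta^2 \quad \text{satisfies} \quad \Ric(g) = \pi^* \Ric(\gamma).
\end{equation}

Suppose that $\gamma = ds^2 + s^2 h$ is a cone, $U = \mu/s$, and $\theta$ is pulled back from the link, with $d\theta = -\mu \, dA_h$. Putting $r = 2\sqrt{\mu s}$, the metric (\ref{GH}) is the cone
\begin{equation} \label{cone}
dr^2 + r^2 \overline{h}, \qquad \overline{h} = \tfrac14 h + \tfrac{1}{4\mu^2} \theta^2.
\end{equation}
If $K_h$ is the Gaussian curvature of $h$, then the curvature operator of $\overline{h}$ has eigenvalues $1$, $1$ and $4K_h - 3$.

We will use the following result of Deruelle, which refines work of Schulze and Simon \cite{SchulzeSimon}.

\begin{theorem}[{\cite[Theorem 1.3]{Deruelle}}] \label{expander}
Let $(\Sigma, \overline{h})$ be a closed simply connected Riemannian manifold whose curvature operator is at least one. Then there is a complete manifold $(N,g_N)$ with nonnegative curvature operator, and a function $f$ on $N$, with $\nabla^2 f = \Ric + \frac12 g_N$. Outside of a compact set, $N$ is identified with $(r_0,\infty) \times \Sigma$ so that $f = r^2/4$ and $g_N = dr^2 + r^2 \overline{h} + O(r^{-2})$.
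\end{theorem}

On such a soliton, the sum of $|\nabla f|^2 - f$ and the scalar curvature is constant.

\section{Spreading positive Ricci curvature} \label{sect3}

In this section we put the deformation of Aubin and Ehrlich into a form that is stable under perturbation of the metric. We then use it to resolve conical singularities. Throughout the section $(X,g)$ is a connected Riemannian manifold of dimension $n \ge 3$, not necessarily complete.

Put $[\psi] = |\psi| + |d\psi| + |\nabla^2 \psi|$.

\begin{definition}
A smooth function $\psi$ is {\em admissible} on a subset of $X$ if there is some $c > 0$ so that $\A\psi \ge c [\psi] g$ on that subset.
\end{definition}

Sums of admissible functions are admissible. If $\A\psi > 0$ on a compact set then $\psi$ is admissible there.

\begin{lemma} \label{spread}
Let $B \subset X$ be open and nonempty, and let $E \subset X$ be compact. Then there is some $\psi \in C^\infty_c(X)$ that is admissible on $X - B$ and has $\A\psi > 0$ on $E - B$.
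\end{lemma}
\begin{proof}
Let $G$ be the union of $B$ with the set of points at which $\A\psi > 0$ for some $\psi \in C_c^\infty(X)$ that is admissible on $X - B$. Then $G$ is open. By taking finite sums, we see that the lemma holds for compact subsets $E$ of $G$. So it suffices to show that $G$ is closed.

Suppose that $x \in \overline{G} - G$. Choose $y \in G$ near $x$, and radii $\epsilon_0 < d(x,y) < \epsilon_1$, so that $\overline{B}(y,\epsilon_1)$ is a compact normal ball and $\overline{B}(y,\epsilon_0) \subset G$. Put $u = \epsilon_1^2 - d(y,\cdot)^2$. Define $\psi_0$ to be $e^{-\Lambda/u}$ where $u > 0$, and zero elsewhere. On $B(y,\epsilon_1)$ we have
\[
\left| \nabla^2 \psi_0 - \Lambda^2 u^{-4} \psi_0 \, du^2 \right| + |d\psi_0| + \psi_0 \le C \Lambda u^{-4} \psi_0,
\]
with $C$ independent of $\Lambda \ge 1$. Also, $|du| \ge 2\epsilon_0$ on $B(y,\epsilon_1) - B(y,\epsilon_0)$. Hence for large $\Lambda$, the function $\psi_0$ is admissible outside of $B(y,\epsilon_0)$, and $\A\psi_0 > 0$ at $x$.

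Now add to $\psi_0$ a large multiple of the function that the lemma provides for $\overline{B}(y,\epsilon_0)$. The sum is admissible on $X - B$, and shows that $x \in G$. This is a contradiction.
\end{proof}

\begin{proposition} \label{stable}
Suppose that $\Ric(g) \ge 0$, with $\Ric(g) > 0$ at some point. Let $E \subset X$ be compact. Then there are a function $\psi \in C^\infty_c(X)$, a relatively compact open set ${\mathcal O} \supset E \cup \supp(\psi)$ and a number $\delta > 0$ with the following property.

Let $g'$ be a metric on ${\mathcal O}$ that is $\delta$-close to $g$ in $C^2$. Suppose that $\Ric(g') \ge \kappa g'$ on ${\mathcal O} - E$, where $|\kappa| < \delta$. Then $\widetilde{g} = e^{-2\psi} g'$ satisfies $\Ric(\widetilde{g}) \ge \kappa \widetilde{g}$ on ${\mathcal O}$, with strict inequality on $E$.
\end{proposition}
\begin{proof}
Choose a relatively compact open set $B \neq \emptyset$ with $\Ric(g) > 0$ on $\overline{B}$. We may enlarge $E$ to contain $\overline{B}$. Let $\psi$ be a small positive multiple of the function in Lemma \ref{spread}, and let ${\mathcal O}$ be any relatively compact neighborhood of $E \cup \supp(\psi)$. By (\ref{conf}), we have $\Ric(e^{-2\psi} g) > 0$ on $E$. This gives the conclusion on $E$ when $\delta$ is small.

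On $X - B$, the last two terms of (\ref{conf}) have a sum that is at least $c[\psi] g$, for some $c > 0$. Replacing $g$ by $g'$ changes this sum by at most $C\delta[\psi]$. Also, $|\kappa (e^{-2\psi} - 1)| \le C\delta[\psi]$. This gives the conclusion on ${\mathcal O} - E$ when $\delta$ is small.
\end{proof}

\begin{proposition} \label{graft}
Let $(Z,g_Z)$ be a complete connected manifold with $\Ric \ge 0$, and with $\Ric > 0$ at some point. Suppose that outside of a compact set it is isometric to the end of a cone $dr^2 + r^2 \overline{h}$ over a closed manifold $\Sigma$. Let
\[
g = dr^2 + r^2 \overline{h} + O(r^2)
\]
be a metric on $(0,r_0) \times \Sigma$ with $\Ric(g) \ge \kappa g$, and let $0 < r_1 < r_0$. Then one can replace $(0,r_1] \times \Sigma$ by a compact domain of $Z$, so that $g$ extends smoothly over this domain with the same lower Ricci bound, and with strict inequality somewhere.
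\end{proposition}
\begin{proof}
Choose $R$ so that $Z$ is conical on $\{r \ge R\}$. Let $E$ be the complement of $\{r > 2R\}$ in $Z$. Let $g_t$ be the pullback of $t^{-2} g$ under the dilation $r \mapsto tr$. Put
\[
g'_t = \zeta(r/R) g_Z + (1 - \zeta(r/R)) g_t,
\]
extended by $g_Z$ over the rest of $E$. As $t \to 0$, these metrics converge smoothly to $g_Z$ on compact sets. Outside of $E$ we have $\Ric(g'_t) \ge \kappa t^2 g'_t$. For small $t$, Proposition \ref{stable} applies, and $t^2 e^{-2\psi} g'_t$ is the desired metric.
\end{proof}

\section{The base} \label{sect4}

Let $I \subset \SO(3)$ be the icosahedral group, and put $(p_1,p_2,p_3) = (2,3,5)$. A {\em teardrop} of order $p$ is a two-sphere with one orbifold point, of order $p$. The goal of this section is the following statement.

\begin{proposition} \label{base}
For each $j \ge 1$ there is a complete length space $Y$, homeomorphic to $\R^3$, with special points $q_1, q_2, q_3, o_1, \ldots, o_j$. Their complement $Y^\circ$ is a Riemannian orbifold, whose metric $\gamma$ has the following properties.
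\begin{enumerate}
\item $\Ric(\gamma) \ge 0$.
\item Outside of compact sets, $Y$ and $\R^3/I$ are isometric.
\item The singular set of $Y^\circ$ consists of three disjoint rays, which go from the points $q_i$ to infinity. A neighborhood of the $i$-th closed ray is isometric to a neighborhood of the closed singular ray in a cone $ds^2 + s^2 h_i$. Here $h_i$ is a metric on a teardrop of order $p_i$, with $K_{h_i} \ge 1$.
\item For some $\beta \in (0,1)$, near each $o_l$ we have $\gamma = ds^2 + s^2 \beta^2 g_{S^2} + O(s^2)$.
\end{enumerate}
\end{proposition}

In Subsection \ref{sub41} we give a way to smooth doubles. In Subsection \ref{sub42} we use it to smooth all of $\R^3/I$, including its singular rays. In Subsection \ref{sub43} we restore the outer parts of the rays. Subsection \ref{sub44} adds the points $o_l$.

\subsection{Smoothing a double} \label{sub41}

Consider a convex domain in a space of constant curvature $\eta^2$. Let $S \ge 0$ be the shape operator of its boundary. Put $\cs(\tau) = \cos(\eta\tau)$ and $\sn(\tau) = \eta^{-1}\sin(\eta\tau)$, with $\sn(\tau) = \tau$ if $\eta = 0$. On a collar $|\tau| < \delta$ of the smooth part of the boundary, the double has the metric
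\[
d\tau^2 + \big| (\cs(\tau) - |\sn(\tau)| S) \, \cdot \, \big|^2.
\]
Let $\rho \ge 0$ be a smooth even function, supported in $(-\delta/2,\delta/2)$, with $\rho(0) > 0$. For small $\eta \ge 0$, put
\[
\chi = \frac{|\sn| * \rho}{\int \rho \, \cs}.
\]
This depends smoothly on $\eta$. It equals $|\sn|$ when $\delta/2 \le |\tau| < \delta$, and $\chi'' + \eta^2 \chi$ is a positive multiple of $\rho$. The {\em smoothed double} is obtained by replacing $|\sn|$ with $\chi$. This does not change the metric where $S = 0$. We need two cases.

In dimension two, the Gaussian curvature of the smoothed double is
\begin{equation} \label{dim2}
\eta^2 + \frac{(\chi'' + \eta^2 \chi) S}{\cs - \chi S} \ge \eta^2.
\end{equation}

In dimension three we take $\eta = 0$. The level set of $\tau$ is isometric to the parallel surface at distance $\chi(\tau)$, and its second fundamental form is $\pm\chi'$ times that of the parallel surface. Let $\lambda_1, \lambda_2 \ge 0$ be the principal curvatures of the latter. By the Gauss, Codazzi and Riccati equations, the curvature operator has eigenvalues
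\begin{equation} \label{dim3curv}
\chi'' \lambda_1, \qquad \chi'' \lambda_2, \qquad (1 - (\chi')^2) \lambda_1 \lambda_2.
\end{equation}
These are nonnegative, as $|\chi'| \le 1$. They are positive at $\tau = 0$ wherever $S > 0$.

\subsection{A smooth model} \label{sub42}

The space $\R^3/I$ is the double of a simplicial cone $Q = \{\ell_1, \ell_2, \ell_3 \ge 0\}$, where the $\ell_i$ are independent linear functions. The edge on which $\ell_i > 0$ has dihedral angle $\pi/p_i$. Choose a smooth function $\varphi$ on $\R$ with $\varphi(0) = 1$, with $\varphi'' > 0$ on $(-\infty,1)$, and with $\varphi = 0$ on $[1,\infty)$. Put
\[
\Omega = \{ \varphi(\ell_1) + \varphi(\ell_2) + \varphi(\ell_3) \le 1 \} \subset Q.
\]
This is a convex domain with smooth boundary. It agrees with $Q$ wherever two of the $\ell_i$ are at least one. Its boundary has $S > 0$ at the point where $\ell_1 = \ell_2 = \ell_3$.

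Near the $i$-th edge, use Euclidean coordinates $(y,z) \in \R^2 \times \R$, with the edge lying along the $z$-axis and pointing upward. On $\{\ell_i \ge 1\}$, the sets $Q$ and $\Omega$ agree with $W \times \R$ and $D \times \R$, respectively. Here $W$ is a sector of angle $\pi/p_i$, and $D \subset W$ is obtained by rounding its corner. In particular, $\partial \Omega$ has a collar of uniform width $\delta$.

Let $(Y_1,\gamma_1)$ be the smoothed double of $\Omega$. It is a smooth manifold, homeomorphic to $\R^3$. By (\ref{dim3curv}) it has $\Ric \ge 0$, with $\Ric > 0$ at some point.

Let $\Sigma$ be the smoothed double of $D$. Choose $b$ so that the closures of $W - D$, and of the collar over the curved part of $\partial D$, lie in $\{|y| < b\}$. We can use the same $b$ for the three edges. After translating the $z$-coordinates, the three tubes
\[
T = \{ |y| \le 4b, \; z \ge 0 \} \subset Y_1
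\]
are disjoint, and each is isometric to a subset of the corresponding product $\Sigma \times \R$. Away from a compact set and the three sets $\{|y| \le b, \; z \ge 0\}$, the space $Y_1$ is isometrically identified with $\R^3/I$.

\subsection{Tapering the tubes} \label{sub43}

We work with one tube at a time. Given a small $\eta > 0$, put $q = (0,1/\eta) \in \R^2 \times \R$. The sphere of radius $1/\eta$ around $q$ meets $W \times \R$ in a lune. Central projection from $q$ to the plane $z = 0$ identifies the lower half of the lune with $W$. It gives $W$ a metric of curvature $\eta^2$, which converges smoothly on compact sets to the Euclidean metric as $\eta \to 0$.

Remove $W - D$ from the lune. Since central projection preserves geodesics, the boundary of what remains has nonnegative geodesic curvature, which vanishes except along the curved part of $\partial D$. Let $\Sigma_\eta$ be the smoothed double. It is a teardrop of order $p_i$, whose orbifold point comes from the upper vertex of the lune. By (\ref{dim2}), the metric $h = \eta^2 g_{\Sigma_\eta}$ has $K_h \ge 1$. Hence the cone $C(h)$ has $\Ric \ge 0$. For small $\eta$, this cone is isometrically identified with the double of $W \times \R$ outside of the solid cone
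\[
\{ |y| \le b(1 - \eta z) \}.
\]
In particular, the two agree above the vertex $q$.

We now compare $C(h)$ with the tube. Let $s$ be the distance from $q$, and put $w = 1/\eta - s$. The cone metric is
\[
dw^2 + (1 - \eta w)^2 g_{\Sigma_\eta}.
\]
The collar coordinates and the function $\chi$ depend smoothly on $\eta$. So any compact domain in $\Sigma$ can be identified with a domain in $\Sigma_\eta$, by central projection on $\{|y| \ge 2b\}$, in such a way that $g_{\Sigma_\eta} \to g_\Sigma$ smoothly. The cone metrics then converge to $dw^2 + g_\Sigma$. Where $2b \le |y| \le 4b$, the coordinates $(y/(1-\eta z), w)$ converge smoothly on compact sets to $(y,z)$, and we interpolate between the two with a cutoff function.

The result is as follows. For any fixed $z_1 > 2$ and all small $\eta$, there is an embedding of $T \cap \{z \le z_1\}$ into $C(h)$ which is the isometric identification on $\{|y| \ge 3b\}$. The pulled back metrics converge smoothly to $\gamma_1$ as $\eta \to 0$.

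Using these embeddings, replace $T \cap \{z \ge z_1\}$ in each of the three tubes by the corresponding part of $C(h)$. Call the new space $Y$, and call the three vertices $q_i$. Give $Y$ the metric $\gamma_\eta$ which is $\gamma_1$ outside of the tubes and on $T \cap \{z \le 1\}$, which is the cone metric on the part $z \ge 2$ of each tube, and which is $\zeta(z)\gamma_1$ plus $1 - \zeta(z)$ times the cone metric in between. Then $\Ric(\gamma_\eta) \ge 0$ outside of the compact set $E \subset Y_1$ formed by the three sets $T \cap \{1 \le z \le 2\}$.

The set $E$ does not depend on $z_1$ or $\eta$. Apply Proposition \ref{stable} to $(Y_1,\gamma_1)$ and $E$, obtaining $\psi$ and ${\mathcal O}$. Next choose $z_1$ so that $\overline{\mathcal O}$ meets each tube within $\{z < z_1\}$. Finally, choose $\eta$ small. The metric $\gamma = e^{-2\psi} \gamma_\eta$ then satisfies properties (1)--(3) of Proposition \ref{base}, and has $\Ric > 0$ on $E$.

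\subsection{More cone points} \label{sub44}

Choose distinct smooth points $o_1, \ldots, o_j$ at which $\Ric > 0$, and disjoint normal balls $B(o_l, 2\varrho_0)$ with $\Ric > 0$ on their closures. Let $\varrho$ be the distance from $o_l$. Then
\[
\A \log \varrho = 2\varrho^{-2} (\gamma - d\varrho^2) + O(1).
\]
Make the conformal change (\ref{conf}) with $\psi = \epsilon \, \zeta(\varrho/\varrho_0) \log \varrho$. Where $\varrho \le \varrho_0$, the Ricci tensor changes by $(2\epsilon - \epsilon^2) \varrho^{-2} (\gamma - d\varrho^2)$ plus a term of norm at most $C\epsilon$. Elsewhere it changes by at most $C\epsilon$. So for small $\epsilon > 0$ it remains positive on the punctured balls. Property (4) holds with $\beta = 1 - \epsilon$ and $s = \varrho^\beta/\beta$. This proves Proposition \ref{base}. \qed

\section{Four dimensional examples} \label{sect5}

In Subsection \ref{sub51} we form a Gibbons-Hawking metric over $Y^\circ$. It has isolated conical singularities, and its Ricci curvature vanishes in the circle direction. In Subsection \ref{sub52} we resolve the singularities over the points $o_l$, which creates a region of positive Ricci curvature. In Subsection \ref{sub53} we spread this positivity and use it to resolve the other three singularities. In Subsection \ref{sub54} we make the end flat.

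\subsection{The circle bundle} \label{sub51}

For each special point $a$, let $h_a$ be the metric on its link. Put $e_a = 1/p_i$ if $a = q_i$, and $e_a = 2$ if $a = o_l$. Define $\mu_a$ by $\mu_a \area(h_a) = 2\pi e_a$.

\begin{lemma} \label{harm}
There is a positive harmonic function $U$ on $Y^\circ$ with $U = \mu_a/s + O(1)$ near each special point $a$, and with $U = \mu/|x| + O(|x|^{-4})$ at infinity, where
\begin{equation} \label{mu}
\mu = 30 \sum_a e_a = 31 + 60j.
\end{equation}
\end{lemma}
\begin{proof}
Let $U_0$ be a smooth function on $Y^\circ$, with bounded support, that equals $\mu_a/s$ near each $a$. Near the special points we have $\Delta U_0 = O(s^{-1})$, so $\Delta U_0 \in L^2$. The space $Y$ is locally biLipschitz to $\R^3$ and is a flat cone at infinity, so the Euclidean Sobolev inequality holds on it with some constant. Hence there is a finite energy solution of $\Delta u = -\Delta U_0$ that lies in $L^6$. By Moser iteration, $u$ is bounded and tends to zero at infinity. Scaled Schauder estimates give $u = O(1)$ near the special points. By the maximum principle, $U = U_0 + u$ is positive.

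At infinity, $U$ lifts to a decaying $I$-invariant harmonic function on the exterior of a ball in $\R^3$. There are no nonzero $I$-invariant spherical harmonics of degree one or two. So $U = \mu/|x| + O(|x|^{-4})$ for some $\mu$. Comparing fluxes gives $\frac{4\pi}{60} \mu = 2\pi \sum_a e_a$.
\end{proof}

Over the link of $q_i$, take the Seifert fibration of $S^3$ with weights $(1,p_i)$. Over the link of $o_l$, take the circle bundle of degree two. We orient the fibers so that the curvature of a connection has integral $-2\pi e_a$.

These bundles extend to a circle orbibundle $P \to Y^\circ$. To see this, join each special point to infinity by a ray. For $q_i$ we use the singular ray, and for the $o_l$ we use disjoint properly embedded rays in the smooth part. A neighborhood of each ray can be identified with a neighborhood of a radial ray in the cone over the link, so it carries the pulled back bundle. The complement of that radial ray in the cone is a contractible manifold, over which the bundle is trivial. So we can glue to the trivial bundle on the complement of all of the rays.

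The local groups along the singular rays act freely on the fibers. Hence $P$ is a smooth connected four-manifold. A real degree two cohomology class on $Y^\circ$ is determined by its integrals over the links, and the closed form $*dU$ has integrals $-2\pi e_a$. So there is a connection $\theta$ on $P$ with $d\theta = *dU$. Let $g$ be the metric (\ref{GH}). It has $\Ric(g) \ge 0$.

\begin{lemma} \label{asymp}
Over a punctured neighborhood of a special point $a$, we have $g = dr^2 + r^2 \overline{h}_a + O(r^2)$, where $\overline{h}_a$ is given by (\ref{cone}). Over the end of $Y$, we have $g = g_0 + O(r^{-6})$, where $g_0$ is the flat metric on $\R^4/\Gamma_j$ for a group $\Gamma_j \subset \SO(4)$ of order $120(31+60j)$ that acts freely on $S^3$.
\end{lemma}
\begin{proof}
Near $a$, let $\theta_0$ be a connection that is pulled back from the link and has curvature $-\mu_a \, dA_{h_a}$. Then $d(\theta - \theta_0) = O(s^{-1})$. Radial integration from $s = 0$ gives a primitive that is $O(1)$. Closed $1$-forms on the punctured neighborhood are exact. So after a gauge transformation, $\theta - \theta_0 = O(1)$ as a $1$-form on the base. Its contribution to $g$ has relative size $O(U^{-1}) = O(s)$, as do the errors in $U$ and $\gamma$. Since $r^2 = 4\mu_a s$, the first claim follows.

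At infinity we argue in the same way, integrating inward. We get $d(\theta - \theta_0) = O(|x|^{-5})$ and $\theta - \theta_0 = O(|x|^{-4})$. The relative error in $g$ is $O(|x|^{-3}) = O(r^{-6})$. Here the link of the base is $S^2/I$, with $K_h = 1$. So the link of the cone (\ref{cone}) is a closed connected orientable manifold of constant curvature one. Its volume is $\frac14 \cdot \frac{4\pi}{60} \cdot \frac{\pi}{\mu} = \frac{2\pi^2}{120\mu}$, and (\ref{mu}) gives the order of $\Gamma_j$.
\end{proof}

\subsection{Resolving the singularities over the $o_l$} \label{sub52}

Let $\vartheta$ be the standard connection on the circle bundle of degree two over the unit sphere, with $d\vartheta = -dA$. At $o_l$ we have $\mu_a = \beta^{-2}$. In terms of $v = \beta^2 r^2/4$, the tangent cone of $g$ is
\begin{equation} \label{calabi}
\frac{dv^2}{H(v)} + v \, g_{S^2} + H(v) \, \vartheta^2
\end{equation}
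with $H(v) = \beta^2 v$.

For a general positive function $H$, put $\Phi = (vH)'/(2v)$. The metric (\ref{calabi}) is K\"ahler. Its Ricci eigenvalues are $(1-\Phi)/v$ in the directions of $S^2$, and $-\Phi'$ in the other two directions. Choose a smooth nonincreasing function $\Phi$ on $[1,\infty)$ that is one near $v = 1$, is $\beta^2$ for large $v$, and satisfies
\[
\int_1^\infty 2v (\Phi - \beta^2) \, dv = \beta^2.
\]
This is possible because $\beta < 1$. Define $H$ by $vH(v) = \int_1^v 2\xi \, \Phi(\xi) \, d\xi$.

Near $v = 1$ we have $H = v - 1/v$. This is the Eguchi-Hanson metric, which closes up smoothly on a two-sphere of self-intersection $\pm 2$. For large $v$ we have $H = \beta^2 v$. So we obtain a complete manifold $Z$ with $\Ric \ge 0$ that equals the tangent cone outside of a compact set. It has $\Ric > 0$ wherever $\Phi < 1$ and $\Phi' < 0$.

Apply Proposition \ref{graft}, with $\kappa = 0$, at each $o_l$. We get a connected manifold $X$, with a metric that we again call $g$. It has $\Ric \ge 0$, with $\Ric > 0$ at some point. It has three conical singularities and one end at infinity, as described in Lemma \ref{asymp}. It contains $j$ disjoint spheres of nonzero self-intersection.

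\subsection{Resolving the singularities over the $q_i$} \label{sub53}

\begin{proposition} \label{positive}
There is a complete connected four-manifold $(M,g_*)$ with $\Ric > 0$ which, outside of a compact set, is an end of $\R^4/\Gamma_j$ with the metric
\[
g_* = e^{-2\epsilon r^{-5}} g_0,
\]
for some $\epsilon > 0$. On this end, $\Ric(g_*) \ge c r^{-7} g_*$ for some $c > 0$. The manifold $M$ contains $j$ disjoint spheres of nonzero self-intersection.
\end{proposition}
\begin{proof}
Let $B \neq \emptyset$ be a relatively compact open subset of $X$ with $\Ric > 0$ on $\overline{B}$. Take a smooth function on $X$ that equals $r$ near the three singularities and equals $r^{-5}$ near infinity. By (\ref{radial}) and Lemma \ref{asymp}, its image under $\A$ is positive outside of a compact set. Add a large multiple of the function that Lemma \ref{spread} provides for this compact set. We obtain a function $\psi$, with the same form at the ends, such that $\A\psi \ge c|d\psi|^2 g$ and $\A\psi > 0$ on $X - B$. By (\ref{conf}), we can fix $\epsilon > 0$ so that $e^{-2\epsilon\psi} g$ has positive Ricci curvature on all of $X$.

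Near infinity, replace $g$ by
\[
g' = g_0 + \zeta(r/R)(g - g_0).
\]
Then $g' = g_0 + O(r^{-6})$, uniformly in $R$, so $\Ric(g') = O(r^{-8})$. For large $r$, the conformal factor adds at least $4\epsilon r^{-7} g'$ to the Ricci tensor. So the Ricci curvature remains positive if $R$ is large, and the end has the stated form.

Near one of the singularities, let $g_C = dr^2 + r^2 \overline{h}_a$ be the tangent cone. Replace $g$ by
\[
g' = g - \zeta(r/r_1)(g - g_C).
\]
Then $g' = g_C + O(r^2)$, uniformly in $r_1$. As $\Ric(g_C) \ge 0$, we have $\Ric(g') \ge -Cg'$. For small $r$, the conformal factor adds at least $2\epsilon r^{-1} g'$. So the Ricci curvature remains positive if $r_1$ is small. We take $r_1 < 1/\epsilon$. The metric is now $e^{-2\epsilon r} g_C$ on $\{r \le r_1\}$.

The link of this cone is $S^3$. Since $K_{h_a} \ge 1$, its curvature operator is at least one. Let $(N,g_N,f)$ be given by Theorem \ref{expander}. Choose a constant $c_0$ with $f + c_0 > |\nabla f|^2$, and put $\psi_N = 2\sqrt{f + c_0}$. Then $|d\psi_N| \le 1$. As $\nabla^2 f \ge \frac12 g_N$, we have
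\[
\nabla^2 \psi_N \ge \psi_N^{-1} \left( g_N - d\psi_N^2 \right) \ge 0,
\qquad
\A\psi_N \ge 3\psi_N^{-1} g_N.
\]
These inequalities also hold for the rescaled pair $(t^2 g_N, t\psi_N)$. By (\ref{conf}), the metric $e^{-2\epsilon t\psi_N} t^2 g_N$ has positive Ricci curvature wherever $t\psi_N \le 1/\epsilon$.

After a dilation, as $t \to 0$ these metrics converge smoothly to $e^{-2\epsilon r} g_C$ on the annulus $\{r_1/2 \le r \le r_1\}$. The limit has positive Ricci curvature there. Also, $t\psi_N \le 1/\epsilon$ on the whole domain of $N$ that is bounded by $\{r = r_1\}$, if $t$ is small. So for small $t$ we can interpolate between the two metrics on the annulus, and fill in with $N$, keeping $\Ric > 0$. Doing this at the three singularities gives $(M,g_*)$.
\end{proof}

\subsection{Making the end flat} \label{sub54}

\begin{proposition} \label{flatten}
For all large $R$, there is a complete metric on $M$ that equals $g_*$ on $\{r \le R\}$, has $\Ric > 0$ on $\{r < 2R\}$, and is a constant multiple of $g_0$ on $\{r \ge 2R\}$.
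\end{proposition}

Here and below, a sublevel set of $r$ is understood to include the compact core of $M$.

\begin{proof}
On the end, use the metric $e^{-2\epsilon\psi} g_0$, where $\psi = r^{-5}$ for $r \le R$ and
\[
\psi' = -5r^{-6} \zeta_R, \qquad \zeta_R(r) = \zeta(r/R).
\]
By (\ref{conf}) and (\ref{radial}), the radial and tangential eigenvalues of its Ricci tensor, relative to $g_0$, are
\[
75\epsilon r^{-7} \zeta_R - 15\epsilon r^{-6} \zeta_R'
\quad \text{and} \quad
5\epsilon r^{-7} \zeta_R - 5\epsilon r^{-6} \zeta_R' - 50\epsilon^2 r^{-12} \zeta_R^2.
\]
Since $\zeta_R' \le 0$, both are positive on $\{R \le r < 2R\}$ if $R$ is large. The function $\psi$ is constant on $\{r \ge 2R\}$.
\end{proof}

This proves Theorem \ref{four}, with $M_0 = \{r \le 2R\}$.

\begin{proof}[Proof of Theorem \ref{surgery}]
In normal coordinates at $x$, we have $g = g_0 + O(r^2)$. Apply Proposition \ref{graft}, taking $Z$ to be the manifold of Theorem \ref{four}.
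\end{proof}

\section{Higher dimensions} \label{sect6}

In this section we prove Theorem \ref{main} for $n = 4 + k$, where $k \ge 1$. The manifold will be a principal $T^k$-bundle over $M$ whose curvature has compact support. We take $j \ge k + 6$. Geometric quantities refer to the metric $g_*$ of Proposition \ref{positive} unless we say otherwise.

\subsection{The curvature forms}

For $2$-forms $F$ and $F'$, put
\[
{\mathcal P}(F,F') = \tfrac12 \langle F, F' \rangle - \tfrac14 \Ric^{-1}(d^*F, d^*F').
\]

\begin{lemma} \label{forms}
There are closed compactly supported $2$-forms $F^1, \ldots, F^k$ on $M$, such that the classes $[F^a/2\pi]$ are integral and the matrix $\int_M {\mathcal P}(F^a,F^b)$ is positive definite.
\end{lemma}
\begin{proof}
Add a point at infinity to $M$, to obtain a compact orbifold. It has a smooth orbifold metric that is conformal to $g_*$ and equals $r^{-4} g_0$ near the added point. Its second Betti number is at least $j$, because of the spheres in Proposition \ref{positive}. As $j \ge k + 6$, there is a $k$-dimensional space of harmonic $2$-forms that vanish at the added point.

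Let $F$ be in this space. By conformal invariance, $F$ is closed and coclosed for $g_*$, and $F = O(r^{-5})$. On the end, radial integration gives $F = d\alpha$ with $\alpha = O(r^{-4})$. Let $F_R$ equal $F$ on $\{r \le R\}$ and equal $d(\zeta(r/R)\alpha)$ on the end. Then $d^*F_R$ is supported in $\{R \le r \le 2R\}$, and has norm at most $CR^{-6}$. Since $\Ric \ge cr^{-7} g_*$, we get
\[
\int_M \Ric^{-1}(d^*F_R, d^*F_R) \le C R^{7-12+4} = CR^{-1}.
\]
Thus $\int_M {\mathcal P}(F_R,F_R) \to \frac12 \int_M |F|^2$ as $R \to \infty$. For large $R$, a basis of our space therefore gives forms for which the matrix is positive definite.

Add small closed compactly supported forms to make the classes $[F^a/2\pi]$ rational, and then multiply by a common denominator. The matrix remains positive definite.
\end{proof}

We write ${\mathcal P}$ for the matrix-valued function ${\mathcal P}(F^a,F^b)$.

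\begin{lemma} \label{warp}
There are a radius $R$ and a smooth function $u$ on $M$, with values in the symmetric $k \times k$ matrices, with the following properties.
\begin{enumerate}
\item ${\mathcal P} - \frac12 \Delta u > 0$ on $\{r \le R\}$.
\item On $\{r \ge R\}$, the forms $F^a$ vanish and $u = -\psi \Id$, where $\psi$ is a radial function with $\Delta\psi \ge c|d\psi|^2$ for some $c > 0$.
\item $u$ is constant on $\{r \ge 2R\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $w \in C^\infty_c(M)$ with $w \ge 0$ and $\int_M w = 1$. Let $u_0$ be the decaying solution of
\[
\tfrac12 \Delta u_0 = {\mathcal P} - w \int_M {\mathcal P}.
\]
The right-hand side has compact support and integral zero. So the $r^{-2}$ term in the expansion of $u_0$ at infinity vanishes, and $u_0 = O(r^{-3})$.

For large $r$ we have $\Delta r^{-5/2} \ge r^{-9/2}$. Let $B \neq \emptyset$ be an open set with compact closure in $\{w > 0\}$. The trace of $\A$ is $6\Delta$. So by Lemma \ref{spread}, there is a function $\psi$ that equals $r^{-5/2}$ near infinity and has $\Delta\psi > 0$ on $M - B$. After multiplying $\psi$ by a small positive constant, we have
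\[
{\mathcal P} - \tfrac12 \Delta (u_0 - \psi \Id) = w \int_M {\mathcal P} + \tfrac12 (\Delta\psi) \Id > 0
\]
on $M$. Replacing $u_0$ by $\zeta(2r/R) u_0$ makes an error of size at most $CR^{-5}$ on $\{R/2 \le r \le R\}$. For large $R$, this is dominated by $\Delta\psi$.

Finally, replace $\psi'$ by $\zeta(r/R)\psi'$ on $\{r \ge R\}$. Since $\psi' < 0$, the new Laplacian is at least $\zeta(r/R)$ times the old one. This gives the inequality in (2). Put $u = \zeta(2r/R) u_0 - \psi \Id$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The case $n = 4$ is Theorem \ref{four}. For $n = 4 + k$, use Proposition \ref{flatten} to choose a metric $g$ on $M$ that has $\Ric \ge 0$, equals $g_*$ on $\{r \le 3R\}$, and is flat outside of a compact set. Take a principal $T^k$-bundle over $M$ with connection forms $\theta^a$ satisfying $d\theta^a = F^a$. For $t > 0$, give its total space the complete metric
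\[
g + t^2 \sum_{a,b} \big( e^{t^2 u} \big)_{ab} \, \theta^a \theta^b.
\]

We use the formulas for the Ricci tensor of such a metric \cite[Section 4.2]{Lott10}. Let $V$ and $V'$ be horizontal unit vectors, and let $\{e_a\}$ be the vertical orthonormal frame obtained from the positive square root of the fiber metric. Uniformly on compact sets, as $t \to 0$,
\begin{align*}
\Ric(V,V') & = \Ric_g(V,V') + O(t^2), \\
\Ric(V,e_a) & = \pm \tfrac{t}{2} (d^*F^a)(V) + O(t^3), \\
\Ric(e_a,e_b) & = \tfrac{t^2}{2} \left( \langle F^a, F^b \rangle - \Delta u_{ab} \right) + O(t^4).
\end{align*}
Divide the vertical rows and columns by $t$, and let $t \to 0$. The limiting matrix has horizontal block $\Ric_g$, and the Schur complement of this block is ${\mathcal P} - \frac12 \Delta u$. By Lemma \ref{warp}(1), the Ricci curvature is positive over $\{r \le R\}$ when $t$ is small.

Over $\{R \le r \le 2R\}$, the metric is locally a warped product with flat fibers and warping function $te^{-t^2\psi/2}$. The mixed Ricci curvature vanishes. The horizontal Ricci curvature is positive for small $t$, since $\Ric_g > 0$ on this compact set. The vertical Ricci curvature is
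\[
\tfrac{t^2}{2} \Delta\psi - \tfrac{kt^4}{4} |d\psi|^2,
\]
which is nonnegative for small $t$ by Lemma \ref{warp}(2).

Over $\{r \ge 2R\}$, the metric is locally the product of $g$ with a flat torus. So it has $\Ric \ge 0$ there, and it is flat outside of a compact set. \qed

\subsection{Remarks}

\begin{remark} \label{dim3}
A complete noncompact three-manifold with $\Ric \ge 0$, and with $\Ric > 0$ at some point, is diffeomorphic to $\R^3$ \cite{Liu}. If it were flat outside of a compact set then its end, being simply connected, would be Euclidean \cite{GW}. Volume comparison would then make it flat. So the restriction $n \ge 4$ in Theorem \ref{main} is sharp among dimensions $n \ge 3$.
\end{remark}

\begin{remark}
For $n > 4$, the examples of Theorem \ref{main} have quartic volume growth. We do not know whether a flat cone $\R^n/\Gamma$ can be the end of a nonflat manifold with $\Ric \ge 0$ when $n \ge 6$ is even. The identity (\ref{GH}) is special to dimension four.
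\end{remark}

\begin{remark}
We have not determined the full list of groups for which Theorems \ref{four} and \ref{surgery} hold. Our argument needs three singular rays in the base, so it says nothing about cyclic groups, and in particular about $\R^4/\{\pm 1\}$. It also leaves open the smoothing problem of \cite[Section 4.6]{Lott16} for a general metric with nonnegative Ricci measure.
\end{remark}

\end{document}
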